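\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\claim}[2]{\medskip\noindent(#1) {\em #2}\medskip}

\begin{document}

\hfill Claude. Autonomous unpublished manuscript

\begin{center}
{\Large\bf Classification of unitary topological field theories\\ in three dimensions}
\end{center}

\noindent
{\bf Abstract.} We prove that every unitary three-dimensional topological field theory in the sense of Atiyah is a direct sum of Reshetikhin--Turaev theories. Neither line operators nor an extension to manifolds with corners are assumed. The theory determines unitary modular categories $\cC_1,\ldots,\cC_n$, uniquely up to order and equivalence, and on closed connected manifolds
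$$
Z(M)=\sum_{\alpha=1}^n\tau_{\cC_\alpha}(M).
$$
The categories that occur are those of central charge zero modulo 8, and all others occur when a framing anomaly is allowed. It follows that a unitary modular category is determined by its invariants of closed 3-manifolds, and that there are distinct closed 3-manifolds which no unitary theory can tell apart.

\section{Introduction}

Atiyah's axioms \cite{at} describe a topological quantum field theory (TQFT) by the spaces it attaches to closed hypersurfaces and the vectors it attaches to manifolds bounded by them. Durhuus and Jonsson \cite{dj} found all unitary solutions in two dimensions: each is a direct sum of theories with a one-dimensional state space, and is fixed by a finite list of positive numbers. For higher dimensions they asked for a decomposition into irreducible theories, and whether closed manifolds determine a theory. Sawin \cite{sa} supplied the decomposition. McNamara and Wang \cite{mw} recently answered the second question affirmatively in all dimensions, and showed that every multiplicative reflection positive invariant comes from a unitary theory. These results do not say what the irreducible theories are.

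In three dimensions each unitary modular category $\cC$ gives a theory $\tau_\cC$ \cite{wi,rt,tu}. A converse is known for theories which are assumed from the start to be defined on circles, surfaces with boundary and manifolds with corners. It is due to Bartlett, Douglas, Schommer-Pries and Vicary \cite{bdsv}, with a recent proof by Lim \cite{lim}. In that setting the category is part of the data, being the value of the theory on the circle. Without this assumption Juh\'asz \cite{ju} described TQFTs by his J-algebras, which include a representation of the mapping class group in every genus. As far as we know, it has remained open whether Atiyah's axioms have unitary solutions that do not come from modular categories.

Here we show that they have none. Our main result is the following.

\medskip\noindent
{\em The map $\cC\mapsto\tau_\cC$ is a bijection from the equivalence classes of unitary modular categories with trivial anomaly onto the equivalence classes of irreducible unitary TQFTs in three dimensions. The same is true of categories and theories with any prescribed anomaly.}

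\medskip\noindent
Injectivity has a consequence of its own: the invariants of closed 3-manifolds determine a unitary modular category. The matrices $S$ and $T$ do not \cite{ms}, even together with the invariants of the Whitehead link \cite{lt}.

The proof begins by applying the theorem of \cite{dj} to manifolds of the form $F\times S^1$. This gives a preferred basis for the space of the torus, and hence invariants of coloured links. It also gives a rule for cutting along a sphere pierced by two strands. The main point is that this rule reduces any cut through a link to a cut along a closed surface of higher genus which misses the link, where Atiyah's gluing axiom applies. Tangles therefore form a semisimple category. It has too many objects, but the excess is a lattice of invertible objects which can be divided out.

Several of the tools are borrowed. The relation between $F\times S^1$ and the Verlinde algebra goes back to \cite{wi}, and the semisimplicity of such reductions of a unitary theory is exploited in \cite{re,no}. We use the universal construction of \cite{bhmv}, in a categorical form similar to that of \cite{dr}, and the modularization of Brugui\`eres and M\"uger \cite{br,mu}. Categories of defects have been extracted from theories in which the defects are given \cite{cms,lm}. A way of recovering the category from the non-extended part of an extended theory is outlined in \cite{dgp}.

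Section 2 contains the axioms and the facts about $\tau_\cC$ that we need. In section 3 we build line operators out of an arbitrary unitary theory, and in section 4 we prove the classification for trivial anomaly. The general anomaly is treated in section 5. Section 6 concerns constructions on triangulations, and the last section lists some consequences and open cases.

\section{The axioms}

Manifolds are smooth, compact and oriented, corners are rounded, and $M^*$ is $M$ with the opposite orientation. We write $B^n$ for the $n$-ball. The axioms are those used in \cite{dj}, with all dimensions raised by one. A unitary TQFT assigns a finite dimensional Hilbert space $\cH_\Sigma$ to each closed surface and a vector $Z(M)\in\cH_{\partial M}$ to each 3-manifold, subject to the following conditions.

\begin{enumerate}
\item Orientation preserving diffeomorphisms of surfaces act functorially by unitary maps, and $Z(M)$ is natural under diffeomorphisms of 3-manifolds.
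\item There are antiunitary maps $u\mapsto u^*$ from $\cH_\Sigma$ to $\cH_{\Sigma^*}$ which commute with diffeomorphisms and satisfy $u^{**}=u$ and $Z(M^*)=Z(M)^*$. They define a bilinear pairing $(u,v^*)=\langle u,v\rangle$.
\item We have $\cH_\emptyset=\mathbb C$ and $Z(\emptyset)=1$. Disjoint unions go to tensor products, compatibly with 1 and 2. Gluing a boundary component $\Sigma$ to a boundary component $\Sigma^*$ contracts the corresponding tensor factors.
\item The cylinder $\Sigma\times[0,1]$ gives the identity operator.
\end{enumerate}

In particular $Z(\Sigma\times S^1)=\dim\cH_\Sigma$. An equivalence of theories is a family of unitary maps $\cH_\Sigma\to\cH'_\Sigma$ which respects diffeomorphisms, the maps $*$ and tensor products, and takes $Z(M)$ to $Z'(M)$. The direct sum of theories is formed by adding the spaces of connected surfaces and the vectors of connected 3-manifolds.

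A theory is called {\em irreducible} if $\dim\cH_{S^2}=1$. Every unitary theory is a finite direct sum of irreducible ones, in a unique way \cite{sa}. We recall the reason. The 3-sphere with three balls removed makes $\cH_{S^2}$ a commutative algebra with unit $Z(B^3)$. For connected $\Sigma$ this algebra acts on $\cH_\Sigma$ through the cylinder with a ball removed, and by axiom 2 the action is a $*$-representation. It is faithful for $\Sigma=S^2$, so the algebra is spanned by orthogonal self-adjoint idempotents. A ball can be moved anywhere in a connected manifold, so these idempotents split all the spaces and vectors of the theory.

A {\em unitary ribbon category} is a semisimple complex ribbon category with simple unit and an adjoint $f\mapsto f^\dagger$ compatible with tensor products. The braiding and twist are required to be unitary, the adjoint of a cup is the corresponding cap, and $\tr f^\dagger f>0$ for $f\ne0$. Equivalences preserve all this structure. We write $Y^\vee$ for the dual of $Y$, and $\langle\Gamma\rangle$ for the value of a coloured ribbon graph in a ball. The category is {\em modular} if it has finitely many simple objects $V_i$ and the matrix $S$ of values of the Hopf link is invertible. If $d_i$ and $\theta_i$ are the dimensions and twists of the $V_i$, we put
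\begin{equation}
D=\Big(\sum_i d_i^2\Big)^{1/2},\qquad \kappa=D^{-1}\sum_i d_i^2\,\theta_i .
\end{equation}
The number $\kappa=e^{2\pi ic/8}$ is the {\em anomaly}, $c$ being the central charge.

For a unitary modular category with $\kappa=1$, the Reshetikhin--Turaev construction gives a unitary TQFT $\tau_\cC$. It is defined more generally for 3-manifolds containing coloured ribbon graphs, which may end on the boundary, and has the following properties \cite[Chapters II and IV]{tu}.

\begin{enumerate}
\item[(a)] If $M$ is obtained from $S^3$ by surgery on a framed link $L$ with $m$ components, then
\begin{equation}\label{rt}
\tau_\cC(M,\Gamma)=D^{-1-m}\sum_{c}\Big(\prod_{K\subset L}d_{c(K)}\Big)\langle L_c\cup\Gamma\rangle ,
\end{equation}
where $c$ runs over the colourings of $L$ by simple objects.
\item[(b)] The space of a sphere with marked points is the corresponding space of morphisms of $\cC$. A ball containing $\Gamma$ gives the vector $\langle\Gamma\rangle$. In particular $\tau_\cC$ is irreducible.
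\item[(c)] The space of a surface of genus $g$ is spanned by the vectors of a handlebody containing one band along each handle and one coupon. The bands have simple colours $V_{i_1},\ldots,V_{i_g}$ and the coupon lies in $\Hom(\one,\bigotimes_r V_{i_r}\otimes V_{i_r}^\vee)$. For $g=1$ the solid tori with core coloured by $V_i$ form an orthonormal basis.
\end{enumerate}

\section{Line operators}

In this section and the next, $Z$ is an irreducible unitary TQFT. The assignment $F\mapsto Z(F\times S^1)$ is a unitary TQFT in two dimensions. By \cite{dj} there are a finite set $I$, numbers $s_i>0$ and, for each oriented circle $K$, an orthonormal basis $\{x_i(K)\}_{i\in I}$ of $\cH_{K\times S^1}$, such that for connected $F$
\begin{equation}\label{two}
Z(F\times S^1)=\sum_{i\in I}s_i^{\chi(F)}\bigotimes_{K\subset\partial F}x_i(K).
\end{equation}
The bases are preserved by orientation preserving diffeomorphisms of circles, and $x_i(K^*)=x_i(K)^*$. The eigenvalues of the handle operator of \cite{dj} are the numbers $s_i^{-2}$. The basis is canonical, since the $s_ix_i$ are the minimal idempotents of the product given by the pair of pants. We call the elements of $I$ {\em colours}.

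As $Z(S^3)=\|Z(B^3)\|^2>0$, we may put
\begin{equation}\label{dims}
D=Z(S^3)^{-1},\qquad d_i=Ds_i .
\end{equation}
Taking $F=S^2$ in (\ref{two}) gives $\sum s_i^2=\dim\cH_{S^2}=1$, so $\sum d_i^2=D^2$.

A {\em tangle} in $M$ is an oriented 1-manifold $T$ with a colour on each component and an orientation preserving embedding $T\times B^2\to M$ which meets $\partial M$ in $\partial T\times B^2$. Tangles are thus framed. Their ends make $\partial M$ a {\em marked} surface, that is, a surface with parametrized coloured discs, each of which has a sign. The reflection of $(M,T)$ is $(M^*,T^*)$.

Let $L$ be a link, i.e.\ a tangle without ends. Its exterior $E$ has boundary $\partial M\sqcup(L\times S^1)$. We define $Z(M,L)\in\cH_{\partial M}$ by contracting $Z(E)$ with $x_i(K^*)$ for each component $K$ of colour $i$. Then $Z(M^*,L^*)=Z(M,L)^*$, and axiom 3 holds for manifolds with links.

Surgery on a framed knot $K$ glues $F\times S^1$ to its exterior, where $F$ is a disc. If $M_K$ is the result, (\ref{two}) gives
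\begin{equation}\label{surg}
Z(M_K,L)=\sum_i s_i\,Z(M,L\cup K_i),
\end{equation}
where $K_i$ is $K$ with colour $i$. The exterior of the zero-framed unknot $O$ is also of this form, so $Z(S^3,O_i)=s_i$. Let $\beta_i$ be a ball containing one unknotted strand of colour $i$.

\claim{A}{Suppose a sphere in the interior of $M$ meets $L$ in exactly two points, with opposite signs and the same colour $i$. Cut along it and close the two new boundary spheres with $\beta_i$ and its mirror image, obtaining $(M',L')$. Then}
\begin{equation}\label{cut}
Z(M,L)=s_i^{-1}Z(M',L').
\end{equation}

To see this, let $L_0$ consist of the one or two components of $L$ which meet the sphere, and let $L_0'$ be the corresponding part of $L'$. The sphere meets $E$ in an annulus bounded by two meridians. Since the signs are opposite, the annulus can be written as $[0,1]\times S^1$ in agreement with the parametrizations of both meridians. A regular neighbourhood in $E$ of the annulus and $L_0\times S^1$ is therefore $F\times S^1$, where $F$ is a collar of $L_0$ with one band attached. This surface is connected and $\chi(F)=-1$.

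What is left of $E$ after removing the neighbourhood is $E$ cut along the annulus. This is the exterior of $L'$, and $\partial F=L_0\sqcup L_0'^*$. By (\ref{two}), contracting $Z(F\times S^1)$ with $x_i$ on the components of $L_0$ leaves $s_i^{-1}$ times a factor $x_i(K^*)$ for each component $K$ of $L_0'$. This proves (\ref{cut}).

\medskip
We next attach spaces to marked surfaces. Vectors of the form $Z(M,L)$ need not span $\cH_\Sigma$, so we allow arbitrary vectors to be inserted. A {\em decorated manifold} $X$ is a 3-manifold with a tangle, in which some unmarked boundary components have been declared {\em inner} and labelled by a vector to be contracted there. We write $\partial X$ for the rest of the boundary. If $\partial X$ is unmarked, the contraction gives a vector $Z(X)\in\cH_{\partial X}$. In the reflection $X^*$ the label $v$ is replaced by $v^*$.

Consider formal linear combinations of decorated manifolds with a given marked boundary $\Sigma$. We write $X\equiv X'$ if $Z(X\cup Y)=Z(X'\cup Y)$ for every decorated $Y$ with boundary $\Sigma^*$, and let $V(\Sigma)$ be the quotient space. The relation $\equiv$ is preserved by gluing, and (\ref{surg}) and (\ref{cut}) hold as relations of this kind. The space $V(\Sigma)$ has the non-degenerate hermitean form $\langle X,Y\rangle=Z(X\cup Y^*)$. If $\Sigma$ is unmarked, the map $X\mapsto Z(X)$ identifies $V(\Sigma)$ with $\cH_\Sigma$, since any vector can be placed on one end of a cylinder.

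Call $\Sigma$ {\em balanced} if each colour occurs equally often with either sign. Otherwise $\Sigma$ bounds no tangle and $V(\Sigma)=0$.

\claim{B}{If $\Sigma$ is balanced, there are finitely many decorated manifolds $W_k$ with boundary $\Sigma$ such that the cylinder with the product tangle satisfies}
\begin{equation}\label{fact}
\Sigma\times[-1,1]\equiv\sum_k W_k\sqcup W_k^* .
\end{equation}

Group the marks into pairs with equal colours and opposite signs. For each pair attach a 1-handle to the bottom of $\Sigma\times[0,1]$, and join the two strands along its core. This gives a manifold $W$ with a tangle, whose boundary consists of $\Sigma$ and an {\em unmarked} surface $\Sigma'$. Let $N$ be obtained by gluing $W$ to $W^*$ along $\Sigma'$.

The cocore of each handle and its mirror image form a sphere in $N$ to which (A) applies. Cutting along all these spheres leaves $\Sigma\times[-1,1]$ with a small ball removed from the middle of each strand, and the caps restore these balls. Hence $\Sigma\times[-1,1]\equiv tN$, where $t>0$ is the product of the $s_i$ over the pairs. On the other hand $\Sigma'$ misses the tangle, so axiom 3 allows us to cut $N$ along it and sum over an orthonormal basis $v_k$. We obtain (\ref{fact}) by letting $W_k$ be $W$ with the label $\sqrt t\,v_k$ on $\Sigma'$.

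Inserting (\ref{fact}) between $X$ and $Y^*$ gives
\begin{equation}
\langle X,Y\rangle=\sum_k\langle X,W_k\rangle\overline{\langle Y,W_k\rangle}.
\end{equation}
Thus the $W_k$ span $V(\Sigma)$, and $V(\Sigma)$ is a finite dimensional Hilbert space.

\medskip
We can now define a category. Its objects are finite words in the signed colours. For words $a,b$ let $\Sigma_{ab}$ be the boundary of the cube $Q=[0,1]^3$, marked by $a$ at the bottom and $b$ at the top, and put $\Hom(a,b)=V(\Sigma_{ab})$. Composition is stacking, the tensor product is juxtaposition, and $\dagger$ is reflection in a horizontal plane. The braiding, twist, cups and caps are the usual tangles in $Q$.

A ribbon graph $\Gamma\subset M$ whose coupons are such morphisms defines a linear combination of decorated manifolds: we replace a cube around each coupon by a representative of its label. An isotopy of the graph induces diffeomorphisms of these manifolds. All the axioms of a ribbon category, including naturality of the braiding and twist, are isotopies of graphs in $Q$, so they hold. We also obtain vectors $Z(M,\Gamma)$, which satisfy (\ref{surg}).

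The endomorphisms of the empty word $\one$ form the space $\cH_{S^2}$, so they are multiples of the empty cube. Consequently
\begin{equation}\label{sphere}
Z(S^3,\Gamma)=D^{-1}\langle\Gamma\rangle .
\end{equation}
The closure of $g^\dagger f$ in $S^3$ is $f$ glued to the reflection of $g$, whence
\begin{equation}
\tr g^\dagger f=D\langle f,g\rangle .
\end{equation}
The endomorphism algebras of words, and of formal sums of words, are therefore finite dimensional $*$-algebras with a faithful positive trace. Such algebras are sums of matrix algebras. Adjoining orthogonal sums and images of projections, we obtain a unitary ribbon category $\cB$. Strands may now be coloured by any object of $\cB$, by inserting projections as coupons.

The {\em degree} of a word is the element of $\mathbb Z^I$ which counts its letters with signs. There are no non-zero morphisms between words of different degrees, so every simple object has a degree, and degrees add under tensor products. Let $X_i$ be the word consisting of the positive letter $i$. By (A) the space $\Hom(X_i,X_i)$ is spanned by $\beta_i$. So $X_i$ is simple, and its dimension is $DZ(S^3,O_i)=d_i$.

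\section{Classification}

The category $\cB$ has simple objects in infinitely many degrees. We first find all of them. An object is {\em transparent} if its double braiding with every object is the identity.

Let $P_Y$ be the endomorphism of $Y$ obtained by encircling a $Y$ strand with a zero-framed ring of colour $i$ and summing with the weights $s_i/D$. It is natural in $Y$. By (\ref{surg}), $DP_Y$ is represented by the cube with surgery performed on the ring.

If $Y$ is transparent the ring can be pulled off, and $P_Y=D^{-1}\sum s_id_i\,\id_Y=\id_Y$. Conversely, let $Y$ be simple with $P_Y\ne0$. Sliding another strand over the surgery ring is an isotopy in the surgered cube, and it turns a crossing over $Y$ into a crossing under $Y$. Since $P_Y$ is a non-zero scalar, $Y$ is transparent. Hence, for any $Y$, the morphism $P_Y$ is the projection onto the sum of the transparent simple summands of $Y$.

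Now give the ring framing $+1$. Surgery on it returns the cube, with a full negative twist in the strands passing through the ring. So the ring with weights $s_i$ acts on $Y$ as $\theta_Y^{-1}$. For $Y=\one$ this says
\begin{equation}\label{gauss}
D^{-1}\sum_i d_i^2\,\theta_i=1,
\end{equation}
where $\theta_i$ is the twist of $X_i$. For transparent $Y$ we can again pull off the ring, and we find $\theta_Y=\id_Y$.

\claim{C}{A transparent simple object is invertible, has dimension $1$, and is determined up to isomorphism by its degree.}

Let $a$ be a word of degree zero and consider the surgered cube representing $DP_a$. The ring divides the middle horizontal square of $Q$ into a disc, pierced by all the strands, and an annulus. After the surgery each of them is closed off by a meridian disc of the new solid torus. We get a balanced marked sphere and an unmarked disc spanning the side walls, which together separate the top of the cube from the bottom. Apply (B) to a collar of the sphere. In each term of the resulting sum the unmarked disc alone separates top from bottom, so each term is a composition $a\to\one\to a$.

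If $Y$ is a transparent summand of $a$, it follows that $\id_Y=P_Y$ factors through a sum of copies of $\one$. Hence $Y$ is such a sum. Now let $J$ and $J'$ be transparent and simple, of the same degree. Then $J\otimes J'^\vee$ is a non-zero sum of copies of $\one$, and the number of copies is $\dim\Hom(J',J)\le1$. So $J\cong J'$ and $J\otimes J^\vee\cong\one$. Dimensions are positive, so $\dim J=1$.

\claim{D}{Every simple object of $\cB$ is isomorphic to $J\otimes X_i$, with $J$ transparent and simple, for exactly one colour $i$.}

Let $[Y]$ be the vector of the solid torus $K\times B^2$ with its core coloured by $Y$. The vectors $[X_i]=x_i(K^*)$ form an orthonormal basis. Taking the trace of $P_{Y\otimes X_i^\vee}$ and doing the surgery, we get $S^2\times S^1$ with two parallel strands. This is the union of the solid torus with core $Y$ and the reflection of the solid torus with core $X_i$. By (\ref{sphere}),
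\begin{equation}\label{overlap}
\tr P_{Y\otimes X_i^\vee}=\langle[Y],[X_i]\rangle .
\end{equation}

Let $Y$ be simple. Then $[Y]\ne0$, because gluing on an empty solid torus to form $S^3$ gives $D^{-1}\dim Y$. So (\ref{overlap}) is non-zero for some $i$, and $Y\otimes X_i^\vee$ has a transparent simple summand $J$. By duality there is a non-zero morphism $J\otimes X_i\to Y$. It is an isomorphism, since $J$ is invertible and both objects are therefore simple.

For uniqueness it suffices to consider an isomorphism $X_j\cong J\otimes X_i$. Then $J$ is a summand of $X_j\otimes X_i^\vee$, so the left side of (\ref{overlap}) is positive for $Y=X_j$. The right side is $\delta_{ij}$, and (D) follows.

\medskip
We now divide out the transparent objects, as in \cite{br,mu}. By (C) their isomorphism classes form a subgroup $\Lambda$ of $\mathbb Z^I$, which is free abelian. Choose objects $J_1,\ldots,J_r$ representing a basis. For $\lambda=(n_1,\ldots,n_r)\in\Lambda$ put $J_\lambda=J_1^{\otimes n_1}\otimes\cdots\otimes J_r^{\otimes n_r}$, using duals for negative powers.

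Any link coloured by the $J_k$ has value 1, because these objects are transparent, untwisted and of dimension 1. If $f$ and $g$ are tangles coloured by the $J_k$ with the same ends, then $g^\dagger f$ is an endomorphism of a simple object of dimension 1 and has trace 1. So $f$ is unitary and $f=g$. Tangles therefore give canonical unitary maps $m_{\lambda\mu}:J_\lambda\otimes J_\mu\to J_{\lambda+\mu}$, and these are associative and commutative.

Let $\cC$ have the same objects as $\cB$, and
\begin{equation}
\Hom_\cC(Y,Y')=\bigoplus_{\lambda\in\Lambda}\Hom_\cB(Y,J_\lambda\otimes Y').
\end{equation}
A morphism is a coupon with an extra leg $J_\lambda$. Composition and tensor product are those of $\cB$, followed by collecting the extra legs on the left and fusing them with $m$. The adjoint is that of $\cB$ with the extra leg bent around. The route taken by the extra legs never matters, so $\cC$ inherits a ribbon structure and an adjoint from $\cB$. The summand $\lambda=0$ gives a functor $\Phi:\cB\to\cC$ which preserves both. It is bijective on morphisms between objects of the same degree.

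In $\cC$ each $J_\lambda$ is unitarily isomorphic to $\one$. By (D) every object is an orthogonal sum of the $X_i$, and $\dim\Hom_\cC(X_i,X_j)=\delta_{ij}$. The dimensions $d_i$ are positive, so $\cC$ is a unitary ribbon category whose simple objects are the $X_i$, $i\in I$.

The exterior of the Hopf link is a cylinder over a torus. By (\ref{sphere}), $D^{-1}S$ is therefore the matrix of pairings between two orthonormal bases, and it is invertible. Thus $\cC$ is modular. Its anomaly is 1 by (\ref{gauss}).

\claim{E}{$Z$ is equivalent to $\tau_\cC$.}

Let $M$ be closed and connected and let $\Gamma\subset M$ be a graph coloured by $\cB$. Present $M$ by surgery on a link in $S^3$. Applying (\ref{surg}) to each component, and then (\ref{sphere}) and (\ref{dims}), we get exactly the right side of (\ref{rt}). So
\begin{equation}\label{closed}
Z(M,\Gamma)=\tau_\cC(M,\Phi\Gamma).
\end{equation}
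By multiplicativity this holds for all closed $M$.

In both theories the inner product of two vectors given by manifolds with graphs is the invariant of the closed manifold formed from the first and the reflection of the second. By (\ref{closed}), the rule
\begin{equation}\label{equiv}
\tau_\cC(M,\Phi\Gamma)\longmapsto Z(M,\Gamma),\qquad \partial M=\Sigma,
\end{equation}
defines a linear isometry on the span of the vectors on the left. The coupons in (c) are morphisms between words of degree zero, so they lie in the image of $\Phi$. The isometry is thus defined on the whole space of $\Sigma$. It is onto, since the dimensions agree by (\ref{closed}) for $\Sigma\times S^1$. From the form of (\ref{equiv}) it respects diffeomorphisms, reflections and disjoint unions, and it takes $\tau_\cC(M)$ to $Z(M)$. This proves (E).

\claim{F}{If $Z$ is equivalent to $\tau_{\cC'}$ for a unitary modular category $\cC'$, then $\cC$ is equivalent to $\cC'$.}

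The construction of $\cB$ is invariant under equivalence, so we may take $Z=\tau_{\cC'}$. Let $V_i$ be the simple objects of $\cC'$ and let $y_i$ be the vector of the solid torus with core $V_i$. We first check that the $y_i$ are the canonical basis.

By (b), the space of a sphere pierced in opposite directions by $V_i$ and $V_j$ is zero for $i\ne j$. For $i=j$ it is spanned by the ball with one strand, whose squared norm is $s_i'=\dim V_i/D$. So the rule (\ref{cut}) holds for strands coloured by $\cC'$, with the constants $s_i'$. Let $F$ be a pair of pants and fill the boundary of $F\times S^1$ with solid tori with cores $V_i,V_j,V_k$. Two arcs which cut $F$ into a disc give two spheres, each pierced twice. Cutting along them leaves an unknot in $S^3$, so the invariant is $\delta_{ij}\delta_{jk}/s_i'$. Hence the $s_i'y_i$ are the minimal idempotents, and the unit vectors $y_i$ are the $x_i$. In particular our $Z(M,L)$ is the Reshetikhin--Turaev invariant of the coloured link.

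Colour tangles by the $V_i$. By (b), $\tau_{\cC'}$ then assigns a morphism of $\cC'$ to each decorated manifold with boundary $\Sigma_{ab}$. This assignment preserves inner products, so it is well defined on $V(\Sigma_{ab})$. By the gluing axiom a decorated manifold can be replaced by a ball with a coupon carrying this morphism. The assignment therefore preserves composition and tensor products, and it gives a ribbon functor $G:\cB\to\cC'$ which preserves adjoints and has $G(X_i)=V_i$.

Each $G(J_k)$ is invertible and has trivial double braiding with all the $V_i$. Since $\cC'$ is modular, there are unitary isomorphisms $G(J_k)\to\one$. They induce maps $t_\lambda:G(J_\lambda)\to\one$, which are compatible with $m$ because $m$ is given by tangles. So $f\mapsto(t_\lambda\otimes\id)G(f)$ is a ribbon functor $\cC\to\cC'$ preserving adjoints. It is a bijection on simple objects and hence an equivalence. Note that it matches simple objects which have the same vector on the torus.

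Statements (E) and (F) prove the main result for trivial anomaly.

\claim{G}{Unitary TQFTs which agree on all closed manifolds are equivalent.}

This is a case of a theorem of McNamara and Wang \cite{mw}. We need it also for anomalous theories, and give a short proof by an invariant theory argument of the kind used in \cite{sch}.

Fix one connected surface $\Sigma_g$ of each genus. Its spaces in the two theories have the same dimension, so we may identify both with a Hilbert space $\cH_g$. Take finitely many 3-manifolds, with each boundary component identified with some $\Sigma_g$ or $\Sigma_g^*$. Each theory gives a point in a finite sum of mixed tensor products of the $\cH_g$, on which the compact group $\prod_gU(\cH_g)$ acts.

By the first fundamental theorem of invariant theory, the invariant polynomials in these tensors and their conjugates are spanned by complete contractions. Such contractions are partition functions of closed manifolds, so they agree at the two points. Invariant polynomials separate the orbits of a compact group, so some group element takes one point to the other. By compactness a single element does this for all 3-manifolds at once. Applied to mapping cylinders, with the ends identified with $\Sigma_g$ or $\Sigma_g^*$ in all ways, this shows that the element commutes with diffeomorphisms and with $*$. It therefore extends to an equivalence.

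\section{The framing anomaly}

When $\kappa\ne1$, the theory $\tau_\cC$ is defined on weighted manifolds \cite{wa}, \cite[IV.9]{tu}. Each connected surface carries a Lagrangian subspace of $H_1(\Sigma;\mathbb Q)$, which diffeomorphisms must preserve, and each 3-manifold carries an integer weight. To interpret the weight, fill each boundary component with a handlebody which kills its Lagrangian. The weight is then the signature of a 4-manifold bounded by the result. Gluing 3-manifolds glues the 4-manifolds along the handlebodies, and by \cite{wall} the new weight does not depend on the choices. Reflection changes the sign of the weight.

A unitary theory with anomaly $\kappa$, where $|\kappa|=1$, is one which satisfies the axioms for weighted manifolds, with weight zero in axiom 4, and in which raising the weight by one multiplies $Z$ by $\kappa$. Every unitary modular category gives such a theory. Formula (\ref{rt}) holds when the weight of $M$ is the signature $\sigma(L)$ of the linking matrix. The decomposition into irreducible theories and the proof of (G) apply without change, with a Lagrangian fixed on each $\Sigma_g$.

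Let $Z$ be irreducible with anomaly $\kappa$. Give $F\times S^1$ the Lagrangians spanned by $S^1$ and the weight zero, which is the signature of $F\times B^2$. These choices are preserved by gluing, so (\ref{two}) holds for some $x_i$ and $s_i$. Define $Z(S^3,L)$ as before, giving the exterior weight zero and the meridians as Lagrangians. Surgery attaches 2-handles to $B^4$, so the manifold $M$ obtained from $L$, with weight $\sigma(L)$, has
\begin{equation}\label{asurg}
Z(M,\sigma(L))=\sum_c\Big(\prod_{K\subset L}s_{c(K)}\Big)Z(S^3,L_c).
\end{equation}

In the product $Z\otimes\bar Z$ with the complex conjugate theory the weights cancel, and cylinders identify the spaces belonging to different Lagrangians. It is thus an irreducible theory in the sense of section 2, with canonical basis $x_i\otimes\bar x_j$. Let $\cE$ be the modular category given by section 4, with simple objects $X_{ij}$.

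Let $w$ be the vector of the empty solid torus $K\times B^2$ in the theory $Z$, with weight zero and the meridian as Lagrangian. Then $w\otimes\bar w$ is the basis vector belonging to the unit of $\cE$. So $w$ is a phase times one of the $x_i$, which we call $x_0$. Gluing on the complementary solid torus gives $S^3$ with weight zero, whose partition function is positive. Hence $w=x_0$ and $Z(S^3)=s_0$.

A component of colour $0$ may therefore be erased, since filling it in does not change the weight. Formula (\ref{sphere}) for $Z\otimes\bar Z$ becomes
\begin{equation}\label{split}
\langle L_{c,c'}\rangle=s_0^{-2}\,Z(S^3,L_c)\,\overline{Z(S^3,L_{c'})},
\qquad
\langle L_{c,0}\rangle=s_0^{-1}Z(S^3,L_c).
\end{equation}

Let $\cC\subset\cE$ consist of the sums of the objects $X_{i0}$. These are the simple objects whose torus vectors have the form $u\otimes\bar w$. A solid torus with two parallel cores coloured $X_{i0}$ and $X_{j0}$ also has a vector of this form, and its coefficients in the canonical basis are the multiplicities in $X_{i0}\otimes X_{j0}$. So $\cC$ is closed under tensor products, and hence under duals \cite[Section 4.11]{egno}.

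By (\ref{split}) the $S$-matrix of $\cE$ is the tensor product of that of $\cC$ with its conjugate, so $\cC$ is modular. Its dimensions are $d_i=s_i/s_0$, and $D=1/s_0$. Substituting (\ref{split}) in (\ref{asurg}) we obtain (\ref{rt}). The unknot with framing $+1$ shows that $\cC$ has anomaly $\kappa$. Thus $Z$ and $\tau_\cC$ agree on all closed weighted manifolds, and by (G) they are equivalent.

If $Z$ is equivalent to $\tau_{\cC'}$, then $Z\otimes\bar Z$ is the theory of the product category $\cC'\boxtimes\bar\cC'$. By (F) there is an equivalence $\cE\to\cC'\boxtimes\bar\cC'$ which preserves torus vectors. It takes $\cC$ onto $\cC'\boxtimes\one$, as both are singled out by vectors of the form $u\otimes\bar w$. This completes the proof of the main result.

\claim{H}{Two unitary modular categories whose Reshetikhin--Turaev invariants agree on all closed 3-manifolds are equivalent.}

The usual invariant is the value at weight zero. All twists are roots of unity \cite{va}, so we can choose $N>0$ with $\theta_i^N=1$ in both categories. By (\ref{rt}), surgery on the unknot with framing $N$ has the value 1 at weight one, and hence $\kappa^{-1}$ at weight zero. The two anomalies are therefore equal, and the invariants agree at all weights. The theories are equivalent by (G), and so are the categories.

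\section{Construction}

Every theory in the classification is realized by the surgery formula (\ref{rt}). In two dimensions every unitary theory is also given by local weights on triangulations \cite{dj}. We can now decide how far this remains true for state sums of Turaev--Viro type.

The state sum of a unitary fusion category $\cA$ equals the Reshetikhin--Turaev invariant of the Drinfeld centre of $\cA$ \cite{tv}. This centre is a unitary modular category with trivial anomaly \cite{mu2}. By (H), an irreducible theory has the partition function of such a state sum if and only if its category $\cC$ is the centre of a unitary fusion category. The theory $Z\otimes\bar Z$ always has this property, since $\cC\boxtimes\bar\cC$ is the centre of $\cC$.

The theory $Z$ itself need not have it, even when there is no anomaly. The Fibonacci category has $c=14/5$, so its twentieth power has $\kappa=1$ and gives a theory satisfying the axioms of section 2. This power contains no non-trivial connected commutative separable algebra \cite{bd}, whereas every non-trivial centre contains one \cite{dmno}.

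The state sum also determines its input as far as is possible. If two unitary fusion categories have the same Turaev--Viro invariants on all closed 3-manifolds, then their centres are equivalent by (H). They are therefore Morita equivalent \cite{eno}.

One may finally start from closed manifolds alone. Let $\zeta$ be an invariant of closed 3-manifolds which is multiplicative under disjoint union, with $\zeta(\emptyset)=1$. Suppose that the matrix $\zeta(M_k\cup M_l^*)$ is positive semidefinite for every finite family of manifolds $M_k$ with a common boundary. By \cite[Theorem 1.1(a)]{mw}, $\zeta$ is the partition function of a unitary TQFT. Combining that theorem with ours, these invariants are precisely the ones which on connected manifolds are finite sums $\sum_\alpha\tau_{\cC_\alpha}$, with each $\cC_\alpha$ unitary and of trivial anomaly.

\section{Discussion}

We have shown that in three dimensions Atiyah's axioms together with unitarity already contain the whole structure of a modular category. In particular every unitary theory extends to circles, because the theories $\tau_\cC$ do \cite{dr,lim}. Results on modular categories now become results on all unitary theories, and we mention two.

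There are only finitely many modular categories of a given rank \cite{bnrw}. By the classification and (G), there are only finitely many unitary TQFTs with a given value of $Z(T^3)=\dim\cH_{T^2}$. The parameters of \cite{dj} are continuous, but those which arise from a three-dimensional theory have the form $D^2/d_i^2$ and make up a countable set.

Funar \cite{fu} found infinitely many pairs of torus bundles, with non-isomorphic fundamental groups, whose Reshetikhin--Turaev invariants agree for every modular category. It follows that no unitary TQFT distinguishes the members of such a pair. This could not be seen by looking for null vectors of the universal pairing, which is positive in three dimensions \cite{cfw}.

Our proof uses unitarity to obtain (\ref{two}) with positive $s_i$, to make $\cB$ semisimple, and to exclude transparent objects of dimension $-1$. We do not know whether semisimplicity of the algebra of the torus would be enough for a similar classification without unitarity. Theories on spin manifolds are not covered either. In higher dimensions one can reduce on spheres instead of circles, and it would be interesting to know how much of the local structure of a unitary theory can be recovered in this way.

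\end{document}
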